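\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{defi}{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\eps}{\varepsilon}

\title{One coupling for all convex costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This note shows that a log-concave probability measure on a separable Banach space can be transported onto any probability measure by a plan that is optimal for all convex costs at once, up to an absolute factor in the distance. In particular, one plan serves for all the Wasserstein distances $W_p$, $1\le p\le\infty$. An analogous result holds for doubling measures with a $1$-Poincar\'e inequality, and fails for every larger Poincar\'e exponent. The proof combines a Calder\'on--Zygmund decomposition of Sobolev functions with a relaxation of one marginal.
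\end{abstract}

\section{Introduction}

On the real line, the monotone coupling of two probability measures minimizes every increasing convex function of the distance \cite{CSS}. In higher dimensions each cost has its own optimal plan, and information about different costs is hard to combine. Even an estimate such as $W_2^2\le C\,W_1W_\infty$ does not follow from H\"older's inequality, because the two infima on the right are attained at different plans.

The difficulty is familiar in matching theory. One can match $N$ random points of the unit square to a grid with mean distance of order $N^{-1/2}(\log N)^{1/2}$ \cite{AKT}, and also with maximal distance of order $N^{-1/2}(\log N)^{3/4}$ \cite{LS}. Talagrand's ultimate matching conjecture \cite{T} predicts, among other things, that one matching does both. We study the deterministic problem behind this prediction, in which the target is arbitrary and all convex costs are considered together.

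Let $(X,d)$ be a complete separable metric space, and let $\Pi(\mu,\nu)$ be the set of couplings of two Borel probability measures $\mu,\nu$ on $X$. A \emph{convex cost} is a convex function $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$. We call $\pi\in\Pi(\mu,\nu)$ \emph{$C$-universal} if
$$
\int\Phi\Big(\frac{d(x,y)}{C}\Big)\,d\pi\le\int\Phi\big(d(x,y)\big)\,d\pi'
$$
for every convex cost $\Phi$ and every $\pi'\in\Pi(\mu,\nu)$. Such a coupling satisfies
\begin{equation}\label{allp}
\|d\|_{L^p(\pi)}\le C\,W_p(\mu,\nu)\qquad\text{for all }1\le p\le\infty,
\end{equation}
where $W_p(\mu,\nu)=\inf_{\pi'}\|d\|_{L^p(\pi')}$. (For $p=\infty$, take $\Phi(r)=(r-t)_+$ with $t>W_\infty$.)

Which measures $\mu$ have a $C$-universal coupling with every $\nu$, and how does $C$ depend on the dimension? Our answers are as follows.
\begin{enumerate}
\item Universal couplings exist as soon as Lipschitz functions on $(X,d,\mu)$ admit a Calder\'on--Zygmund decomposition. They can be taken to be maps if $\mu$ has no atoms. (Sections 3, 4)
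\item A log-concave measure on a separable Banach space has a $10^7$-universal coupling with every probability measure. Thus the constant depends neither on the dimension nor on the norm. (Section 5)
\item A doubling measure with a $1$-Poincar\'e inequality has universal couplings with all targets. For each $p>1$, this becomes false under a $p$-Poincar\'e inequality. (Section 6)
\item The property is preserved when two spaces are joined at a point, so the $1$-Poincar\'e inequality is not necessary. (Section 6)
\end{enumerate}

We know of no earlier result of this kind for arbitrary targets, even for the uniform measure on a square and the two exponents $1$ and $\infty$. The closest results concern random targets in dimension at least $3$. There, Talagrand \cite{T} constructs matchings with sharp exponential integrability, and Goldman, Koch and Trevisan \cite{GKT} show that the optimal matching for a power cost has all its moments of the right order up to logarithms. For arbitrary targets in a convex domain of $\RR^n$, Bouchitt\'e, Jimenez and Rajesh \cite{BJR} bound the largest displacement of a $W_p$-optimal map by a multiple of $W_p^{p/(p+n)}$, which may be much larger than $W_\infty$. Comparisons of a single Wasserstein distance with a negative Sobolev norm are found in \cite{L,P,ST}.

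The proof has two parts. In Section 2 we show that the problem can be solved on any space if the first marginal is allowed to change by a bounded factor. This leaves the case where $\nu$ is comparable to $\mu$, which is essentially linear. By duality, it asks for a splitting of one Sobolev function into pieces adapted to the different costs. This is provided by the Calder\'on--Zygmund decomposition of Sobolev functions \cite{A}, used in \cite{B,AB} to compute $K$-functionals.

Section 7 returns to matchings and indicates what cannot be improved.

\section{Relaxing one marginal}

We use the following standard facts \cite[Chapters 1 and 4]{V}. The set $\Pi(\mu,\nu)$ is weakly compact. The map $\pi\mapsto\int c\,d\pi$ is lower semicontinuous if $c\ge0$ is. Two couplings with a common marginal can be glued along it. For $t\ge0$, set
$$
u(t)=\min_{\pi\in\Pi(\mu,\nu)}\pi(d>t),\qquad
e(t)=e_{\mu,\nu}(t)=\min_{\pi\in\Pi(\mu,\nu)}\int(d-t)_+\,d\pi .
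$$
Both functions are nonincreasing, $u$ tends to $0$ at infinity, and $\int_t^\infty u\le e(t)$. The minimizers depend on $t$. The next lemma removes this dependence at the price of overloading $\mu$. Its proof is a variant of the deferred acceptance procedure of Gale and Shapley \cite{GS}, in which long moves have priority over short ones.

\begin{lemma}\label{overload}
There is a probability measure $\sigma$ on $X\times X$, with first marginal at most $5\mu$ and second marginal $\nu$, such that $\sigma(d>t)\le4u(t)$ for all $t\ge0$.
\end{lemma}

\begin{proof}
For $j\ge1$ let $t_j=\inf\{t\ge0: u(t)\le2^{-j}\}$. By compactness and lower semicontinuity, some $\pi_j\in\Pi(\mu,\nu)$ satisfies $\pi_j(d>t_j)\le2^{-j}$. Take random variables $Y,Z_1,Z_2,\dots$ such that $(Z_j,Y)$ has law $\pi_j$ for each $j$.

To a sequence $(R_j)_{j\ge1}$ of Borel subsets of $X$ we associate the events
$$
F_j=\{d(Z_j,Y)>t_j\}\cup\{Z_j\in R_j\},\qquad j\ge1,
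$$
and we let $F_0$ be the sure event. Let $r_j$ be the density with respect to $\mu$ of the measure $B\mapsto\PP(F_{j-1}\cap\{Z_j\in B\})$, so that $0\le r_j\le1$. Put
$$
R_j'=\Big\{\sum_{i>j}r_i>4\Big\}.
$$
The map $(R_j)\mapsto(R_j')$ preserves inclusion, up to null sets. If $\mu(R_j)\le2^{-j}$ for all $j$, then $\PP(F_j)\le2^{1-j}$, and hence
$$
\mu(R_j')\le\frac14\sum_{i\ge j}\PP(F_i)\le2^{-j}.
$$
Iterate this map starting from empty sets, and take for each $j$ the union of the increasing iterates. By monotone convergence we obtain a sequence with $R_j'=R_j$ up to null sets and $\mu(R_j)\le2^{-j}$. We fix this sequence.

Let $J$ be the first $j\ge1$ for which $F_j$ does not occur. Since $\PP(J>j)\le\PP(F_j)\le2^{1-j}$, it is finite almost surely. Let $\sigma$ be the law of $(Z_J,Y)$. The event $\{J=j\}$ is contained in $F_{j-1}\cap\{Z_j\notin R_j\}$, so the law of $Z_J$ has density at most $\sum_jr_j\mathbf 1_{X\setminus R_j}$. If $k$ is the first index with $x\notin R_k$, the value of this sum at $x$ is at most $r_k(x)+\sum_{i>k}r_i(x)\le5$. If there is no such index, it is $0$.

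Finally, $d(Z_J,Y)\le t_J$ and $(t_j)$ is nondecreasing. Whenever $u(t)\le2^{-j}$ we have $t_j\le t$, and therefore $\sigma(d>t)\le\PP(J>j)\le2^{1-j}$. Taking the largest such $j$, or letting $j\to\infty$ if $u(t)=0$, gives $\sigma(d>t)\le4u(t)$. If $u(t)>1/2$ this bound is trivial.
\end{proof}

\begin{corollary}\label{relax}
There are a probability density $\rho$ with $1/6\le\rho\le6$ and a coupling $\sigma\in\Pi(\rho\mu,\nu)$ such that
$$
\int(d/5-t)_+\,d\sigma\le e(t)\qquad\text{for all }t\ge0.
$$
\end{corollary}

\begin{proof}
Let $\sigma_1$ be given by Lemma \ref{overload}. Exchanging the roles of $\mu$ and $\nu$ gives $\sigma_2$ with the same tail bound, first marginal $\mu$ and second marginal $h\nu$, where $0\le h\le5$. Set
$$
\sigma=\tfrac15\sigma_2+\big(1-\tfrac15h(y)\big)\sigma_1 .
$$
Its second marginal is $\nu$, its first marginal lies between $\frac15\mu$ and $\frac{26}5\mu$, and $\sigma(d>s)\le5u(s)$. Hence
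$$
\int(d/5-t)_+\,d\sigma=\frac15\int_{5t}^\infty\sigma(d>s)\,ds\le e(5t)\le e(t).\qedhere
$$
\end{proof}

\section{Universal couplings}

Every convex cost has the form $\Phi(r)=\int_{[0,\infty)}(r-t)_+\,dm(t)$ for a positive measure $m$. Consequently, $\pi$ is $C$-universal if and only if
\begin{equation}\label{univ}
\int(d/C-t)_+\,d\pi\le e(t)\qquad\text{for all }t\ge0.
\end{equation}
This is the notion of approximate majorization used in combinatorial optimization \cite{GM}. Bounds of this form behave well under gluing, because convexity gives
\begin{equation}\label{add}
\Big(\frac{r+r'}{C+C'}-t\Big)_+\le\frac{C}{C+C'}\Big(\frac rC-t\Big)_++\frac{C'}{C+C'}\Big(\frac{r'}{C'}-t\Big)_+ .
\end{equation}

For a Lipschitz function $f$, we write $\Lip f$ for its Lipschitz constant and
$$
|\nabla f|(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)},
$$
with the value $0$ at isolated points.

\begin{defi}[Calder\'on--Zygmund property]
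The space $(X,d,\mu)$ satisfies $(CZ)$ with constant $A\ge1$ if, for every bounded Lipschitz function $f$ and every $\lambda>0$, there is a function $g$ such that
\begin{equation*}\tag{$CZ$}
\Lip g\le A\lambda,\qquad\lambda\,\mu(f\ne g)\le A\int(|\nabla f|-\lambda)_+\,d\mu .
\end{equation*}
\end{defi}

By truncating $g$, we may always assume $\inf f\le g\le\sup f$. Two stability properties are immediate. If $(CZ)$ holds on a closed subset carrying $\mu$, it holds on $X$ with the same constant, by McShane's extension theorem. If it holds for $d$, and $d\le d'\le\kappa d$, then it holds for $d'$ with constant $\kappa A$ (use the height $\kappa\lambda$). Examples are given in Sections 5 and 6.

\begin{theorem}\label{main}
Assume that $(X,d,\mu)$ satisfies $(CZ)$ with constant $A$. Then $\mu$ has a $10^5A^4$-universal coupling with every probability measure $\nu$ on $X$.
\end{theorem}

The heart of the matter is the following special case, whose proof occupies Section 4.

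\begin{theorem}\label{bounded}
Assume $(CZ)$ with constant $A$, and let $\nu=\rho\mu$ be a probability measure with $\beta^{-1}\le\rho\le\beta$. Then $\mu$ and $\nu$ have a $384\beta^2A^4$-universal coupling.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\rho$ and $\sigma$ from Corollary \ref{relax}. For fixed $t$, glue $\sigma$ along $\nu$ with a minimizer for $e(t)$. By the triangle inequality and \eqref{add}, the resulting $\gamma\in\Pi(\mu,\rho\mu)$ satisfies $\int(d/6-t)_+\,d\gamma\le e(t)$. Thus $e_{\mu,\rho\mu}(6t)\le6e(t)$ for all $t$.

Theorem \ref{bounded} with $\beta=6$ gives a $C'$-universal coupling $\pi'\in\Pi(\mu,\rho\mu)$, where $C'=13824A^4$. For all $t$,
$$
\int\Big(\frac d{6C'}-t\Big)_+d\pi'=\frac16\int\Big(\frac d{C'}-6t\Big)_+d\pi'\le\frac16\,e_{\mu,\rho\mu}(6t)\le e(t).
$$
Now glue $\pi'$ and $\sigma$ along $\rho\mu$. By \eqref{add}, the resulting coupling of $\mu$ and $\nu$ satisfies \eqref{univ} with $C=6C'+5\le10^5A^4$.
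\end{proof}

Passing from plans to maps costs very little.

\begin{proposition}\label{maps}
If $\mu$ has no atoms and has a $C$-universal coupling $\pi$ with $\nu$, then it has a $(C+1)$-universal coupling with $\nu$ that is induced by a Borel map.
\end{proposition}

\begin{proof}
Recall that a finite measure without atoms can be mapped onto any measure on $X$ of the same mass. Let $w=W_1(\mu,\nu)$. If $w=0$ we take the identity. If $w=\infty$ then $e\equiv\infty$, and any transport map will do.

Otherwise, partition $X$ into countably many Borel sets $B_i$ of diameter at most $w$, and let $T$ map $\mu|_{B_i}$ onto $\pi(B_i\times\cdot)$ for each $i$. Gluing separately for each $i$, we get random variables $Z,Z'$ such that $Z$ has law $\mu$, the pair $(Z',T(Z))$ has law $\pi$, and $d(Z,Z')\le w$. Jensen's inequality gives $(w-t)_+\le e(t)$, and we conclude by \eqref{add}.
\end{proof}

Applying H\"older's inequality to a universal coupling and using \eqref{allp}, we obtain the estimate mentioned at the beginning.

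\begin{corollary}\label{holder}
Suppose that $\mu$ and $\nu$ have a $C$-universal coupling. If $1\le p_0<p<p_1\le\infty$ and $1/p=(1-\theta)/p_0+\theta/p_1$, then
$$
W_p(\mu,\nu)\le C\,W_{p_0}(\mu,\nu)^{1-\theta}\,W_{p_1}(\mu,\nu)^{\theta}.
$$
\end{corollary}

\section{Proof of Theorem \ref{bounded}}

We keep the hypotheses of Theorem \ref{bounded}. We may assume $e(0)<\infty$, since otherwise $e\equiv\infty$.

The bad part of the decomposition will be measured in a seminorm suited to transport. For a bounded Lipschitz function $h$, let
$$
[h]=\sup\ \frac1t\int|h(x)-h(y)|\,d\gamma ,
$$
where the supremum is over all $t>0$ and all positive measures $\gamma$ on $\{d\le t\}$ whose two marginals are at most $\mu$.

\begin{lemma}\label{coarea}
We have $[h]\le4A^2\int_{\{h\ne0\}}|\nabla h|\,d\mu$.
\end{lemma}

\begin{proof}
Fix $t$ and $\gamma$ as above. For $s\in\RR$ and $\eps>0$, let $f=\min(1,(h-s)_+/\eps)$. Then $|\nabla f|\le\eps^{-1}|\nabla h|\mathbf 1_{\{s\le h\le s+\eps\}}$. Apply $(CZ)$ to $f$ with $\lambda=1/(2At)$, so that $|g(x)-g(y)|\le1/2$ whenever $d(x,y)\le t$.

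Let $G_s$ be the set of pairs $(x,y)$ such that $[s,s+\eps]$ lies between $h(x)$ and $h(y)$. On $G_s$ we have $|f(x)-f(y)|=1$, so $\gamma$-almost every pair in $G_s$ has a coordinate in $\{f\ne g\}$. Therefore
$$
\gamma(G_s)\le2\mu(f\ne g)\le\frac{4A^2t}{\eps}\int_{\{s\le h\le s+\eps\}}|\nabla h|\,d\mu .
$$
Integrating over $s\notin[-\eps,0]$ yields
$$
\int\big(|h(x)-h(y)|-2\eps\big)_+\,d\gamma\le4A^2t\int_{\{h\ne0\}}|\nabla h|\,d\mu ,
$$
and we let $\eps\to0$.
\end{proof}

\begin{proposition}[Calder\'on--Zygmund decomposition]\label{cz}
Let $f$ be bounded and Lipschitz, and set $D(\lambda)=\int(|\nabla f|-\lambda)_+\,d\mu$. For each $\lambda\ge0$ there is a bounded function $g$ with
$$
\Lip g\le A\lambda,\qquad[f-g]\le12A^4D(\lambda).
$$
One can take $g=0$ if $\lambda=0$, and $g=f$ if $\lambda\ge\Lip f$.
\end{proposition}

\begin{proof}
The case $\lambda=0$ follows from Lemma \ref{coarea}, and the case $\lambda\ge\Lip f$ is trivial. Otherwise, take $g$ from $(CZ)$. Then
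$$
\int_{\{f\ne g\}}|\nabla(f-g)|\,d\mu\le D(\lambda)+(1+A)\lambda\,\mu(f\ne g)\le3A^2D(\lambda),
$$
and Lemma \ref{coarea} applies to $f-g$.
\end{proof}

The link with transport is the inequality
\begin{equation}\label{pair}
\int h\,d(\nu-\mu)\le2\beta t\,[h]+2e(t)\Lip h,\qquad t>0.
\end{equation}
To see it, write the left side as $\int(h(y)-h(x))\,d\gamma$, where $\gamma$ is a minimizer for $e(t)$. The marginals of $\gamma$ are at most $\beta\mu$, so the set $\{d\le2t\}$ contributes at most $2\beta t[h]$. On its complement we have $d\le2(d-t)_+$, which gives the second term.

We next treat finitely many values of $t$ together. Let $\tau:(0,1]\to(0,\infty)$ be nondecreasing and left-continuous, with finitely many values. Set
$$
S=\int_0^1e(\tau(\lambda))\,d\lambda,\qquad\Psi(a)=\int_0^a\tau(\lambda)\,d\lambda\quad(0\le a\le1).
$$

\begin{proposition}\label{linear}
If $f$ is bounded and $\Lip f\le1$, then
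$$
\int f\,d(\nu-\mu)\le384\beta A^4\int\Psi(|\nabla f|)\,d\mu+24AS .
$$
\end{proposition}

\begin{proof}
We decompose $f$ at heights along which both $\lambda$ and $\tau(\lambda)$ decrease geometrically, a device familiar from $K$-divisibility \cite{BK}. Let $\lambda_0=1$. Given $\lambda_j>0$, put $t_j=\tau(\lambda_j)$ and write $\{\tau\le t_j/2\}=(0,\lambda_j']$, with $\lambda_j'=0$ if this set is empty. Then put
$$
\lambda_{j+1}=\min(\lambda_j/2,\lambda_j').
$$
If $\lambda_{j+1}>0$ then $t_{j+1}\le t_j/2$, so the process stops with $\lambda_{k+1}=0$ for some $k$. Moreover,
\begin{equation}\label{lac}
\tau(\lambda)\ge t_j/2\qquad\text{if }2\lambda_{j+1}<\lambda\le1,
\end{equation}
because such a $\lambda$ exceeds $\lambda_j$ or $\lambda_j'$.

Let $g_j$ be given by Proposition \ref{cz} at height $4\lambda_j$, with $g_0=f$ and $g_{k+1}=0$. Then $f=\sum_{j=0}^kh_j$, where $h_j=g_j-g_{j+1}$ satisfies
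$$
\Lip h_j\le6A\lambda_j,\qquad[h_j]\le[f-g_j]+[f-g_{j+1}]\le24A^4D(4\lambda_{j+1}).
$$
Apply \eqref{pair} to $h_j$ with $t=t_j$ and sum over $j$:
\begin{equation}\label{sums}
\int f\,d(\nu-\mu)\le48\beta A^4\sum_{j=0}^kt_jD(4\lambda_{j+1})+12A\sum_{j=0}^k\lambda_je(t_j).
\end{equation}

The intervals $(\lambda_j/2,\lambda_j]$ are disjoint, and $e(\tau(\lambda))\ge e(t_j)$ on the $j$th one. So the second sum is at most $2S$.

For the first sum, let $0<a\le1$, and let $i$ be the first index with $a>4\lambda_{i+1}$. By \eqref{lac}, $\tau\ge t_i/2$ on $[a/2,a]$, so $\Psi(a)\ge at_i/4$. Hence
$$
\sum_{j=0}^kt_j(a-4\lambda_{j+1})_+\le a\sum_{j=i}^kt_j\le2at_i\le8\Psi(a).
$$
Taking $a=|\nabla f|(x)$ and integrating, we see that the first sum in \eqref{sums} is at most $8\int\Psi(|\nabla f|)\,d\mu$.
\end{proof}

The Hopf--Lax formula turns this linear estimate into a transport estimate, as in \cite{BoGL,L}.

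\begin{proposition}\label{hopf}
With $C=384\beta^2A^4$, there is $\pi\in\Pi(\mu,\nu)$ such that
$$
\int_0^1\!\!\int\big(d/C-\tau(\lambda)\big)_+\,d\pi\,d\lambda\le S .
$$
\end{proposition}

\begin{proof}
For $r,s\ge0$ let $c_s(r)=\int_0^1(r-Cs\tau(\lambda))_+\,d\lambda$. For a bounded continuous function $\varphi$, set
$$
\varphi_s(y)=\inf_{x\in X}\big\{\varphi(x)+c_s(d(x,y))\big\}.
$$
This function is bounded and $1$-Lipschitz in $y$. It is nonincreasing and Lipschitz in $s$, uniformly in $y$, and $\varphi_0\le\varphi$. By Kantorovich duality \cite[Theorem 5.10]{V},
\begin{equation}\label{dual}
\min_{\pi\in\Pi(\mu,\nu)}\int c_1(d)\,d\pi=\sup_\varphi\Big(\int\varphi_1\,d\nu-\int\varphi\,d\mu\Big).
\end{equation}

We claim that, for $s>0$,
\begin{equation}\label{hj}
\partial_s\varphi_s(y)\le-C\,\Psi\big(|\nabla\varphi_s|(y)\big)
\end{equation}
whenever the derivative exists. Let $a=|\nabla\varphi_s|(y)$. The claim is clear if $a=0$, so assume $a>0$. Since $c_{s+\eps}(r+r')\le c_s(r)+c_\eps(r')$, we have for $z\in X$ and $0<\eps<s$
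$$
\varphi_{s+\eps}(y)\le\varphi_s(z)+c_\eps(d(y,z)),\qquad
\varphi_s(z)\le\varphi_{s-\eps}(y)+c_\eps(d(y,z)).
$$
Choose $\eps=d(y,z)/(C\tau(a))$, for which $c_\eps(d(y,z))=C\eps\,(a\tau(a)-\Psi(a))$. As $z\to y$, the two inequalities give
$$
\frac{|\varphi_s(z)-\varphi_s(y)|}{\eps}\le-\partial_s\varphi_s(y)+Ca\tau(a)-C\Psi(a)+o(1).
$$
The upper limit of the left side is $Ca\tau(a)$, and \eqref{hj} follows.

The function $I(s)=\int\varphi_s\,(1-s+s\rho)\,d\mu$ is Lipschitz on $[0,1]$. By Fubini's theorem, for almost every $s$ the derivative $\partial_s\varphi_s$ exists $\mu$-almost everywhere. For such $s$, dominated convergence, \eqref{hj} and Proposition \ref{linear} give
$$
I'(s)\le-\frac C\beta\int\Psi(|\nabla\varphi_s|)\,d\mu+\int\varphi_s\,d(\nu-\mu)\le24AS\le CS .
$$
Thus $\int\varphi_1\,d\nu-\int\varphi\,d\mu\le I(1)-I(0)\le CS$. It remains to insert this in \eqref{dual} and divide by $C$.
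\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
For $t>0$, let $\Pi_t$ be the compact set of couplings satisfying $\int(d/C-t)_+\,d\pi\le e(t)$. A coupling that belongs to all the $\Pi_t$ satisfies \eqref{univ}, the case $t=0$ following by monotone convergence. So it suffices to show that $\Pi_{\tau_1}\cap\dots\cap\Pi_{\tau_m}$ is nonempty whenever $0<\tau_1<\dots<\tau_m$.

Consider the set of $z\in\RR^m$ for which some $\pi\in\Pi(\mu,\nu)$ satisfies $\int(d/C-\tau_i)_+\,d\pi\le z_i$ for all $i$. It is nonempty, convex, closed, and stable under increasing the coordinates. If it did not contain $(e(\tau_i))_i$, strict separation would give weights $a_i\ge0$ with sum $1$ such that
$$
\sum_ia_i\,e(\tau_i)<\sum_ia_i\int(d/C-\tau_i)_+\,d\pi\qquad\text{for all }\pi\in\Pi(\mu,\nu).
$$
This contradicts Proposition \ref{hopf} for the step function $\tau$ that takes the value $\tau_i$ on an interval of length $a_i$.
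\end{proof}

\section{Log-concave measures}

A probability measure on $\RR^n$ is log-concave if it has a density $e^{-V}$ on an affine subspace, where $V$ is convex and lower semicontinuous with values in $(-\infty,\infty]$. A probability measure on a separable Banach space is log-concave if its images under all continuous linear maps into finite-dimensional spaces are \cite{Bo}. Gaussian measures and uniform measures on convex bodies are the main examples.

\begin{theorem}\label{logconcave}
Let $\mu$ be a log-concave probability measure on a separable Banach space. Then $\mu$ has a $10^7$-universal coupling with every probability measure $\nu$ on that space. If $\mu$ has no atoms, the coupling can be chosen to be induced by a map.
\end{theorem}

We need $(CZ)$ with an absolute constant. Dimension-free Lusin approximations by Lipschitz functions were obtained in \cite{ABT} for exponents larger than $1$. Here the exponent is $1$ and the norm is arbitrary, so we give a full proof. The good part is defined by a variational problem, as in the decomposition of $L^1$ functions in \cite{OSS}. We test it against a resolvent that preserves the constraint, a classical idea from the theory of monotone operators \cite{Br}.

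\begin{proposition}\label{czlog}
A log-concave probability measure on a finite-dimensional normed space satisfies $(CZ)$ with constant $3$.
\end{proposition}

\begin{proof}
\emph{Reductions.} By the stability properties noted in Section 3, we may assume that $\mu=e^{-V}dx$ on $\RR^n$, and it is enough to obtain the constant $2$ for a dense class of norms. We therefore assume that the squares of the norm $\|\cdot\|$ and of its dual $\|\cdot\|_*$ are smooth, with positive definite Hessians, away from $0$. In this proof $\nabla f$ is the usual gradient, so that the slope of Section 3 equals $\|\nabla f\|_*$ almost everywhere.

We may also assume that $V$ is smooth and convex on $\RR^n$, with bounded first and second derivatives. Indeed, let $V_k$ be a mollification at scale $k^{-2}$ of $x\mapsto\inf_y(V(y)+k\|x-y\|)$. Since $V$ grows at least linearly, $e^{-V_k}\to e^{-V}$ pointwise and in $L^1$. Suppose that $g_k$ satisfies $(CZ)$ for given $f,\lambda$ and the normalization of $e^{-V_k}dx$, with $\inf f\le g_k\le\sup f$. A subsequence converges pointwise to some $g$, and along it $\mathbf 1_{\{f\ne g\}}\le\liminf\mathbf 1_{\{f\ne g_k\}}$. By Fatou's lemma, $g$ satisfies $(CZ)$ for $\mu$.

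Now fix $f$ and $\lambda$, and put $L=2\lambda$. Let $g$ be the projection of $f$, in $L^2(\mu)$, onto the closed convex set of $L$-Lipschitz functions. It is bounded, since truncating it at $\inf f$ and $\sup f$ does not increase its distance to $f$. Let $U=\{f\ne g\}$. We shall prove that
\begin{equation}\label{sun}
L\,\mu(U)\le\int_U\|\nabla f\|_*\,d\mu .
\end{equation}
Subtracting $\lambda\mu(U)$ from both sides then gives $(CZ)$ with constant $2$.

\medskip
\emph{Step 1: $\|\nabla g\|_*=L$ almost everywhere in $U$.} Suppose $f(x_0)>g(x_0)$, the other case being symmetric. Let $B$ be an open ball centred at $x_0$, and let $\tilde g(x)=\min_{y\notin B}(g(y)+L\|x-y\|)$. This function is $L$-Lipschitz and equals $g$ outside $B$. If $B$ is small enough, then $g\le\tilde g\le f$ in $B$, so $\tilde g=g$ by minimality. Hence $g$ decreases with slope $L$ along a segment starting at $x_0$. This gives $\|\nabla g(x_0)\|_*=L$ if $g$ is differentiable at $x_0$.

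\medskip
\emph{Step 2: a family of competitors.} Choose a smooth even function $K\ge0$ on $\RR^n$, with bounded and uniformly positive definite Hessian, such that $K(\xi)=\frac12\|\xi\|_*^2$ for $\|\xi\|_*\ge L/2$. A regularized maximum of $\frac12\|\xi\|_*^2$ and $\delta(1+\xi\cdot\xi)$, with $\delta$ small, will do. For $s>0$, let $h=g_s$ minimize
$$
\int\Big(\frac12(h-g)^2+sK(\nabla h)\Big)\,d\mu
$$
among the functions with $h,\nabla h\in L^2(\mu)$. By truncation, $h$ is bounded. It is a weak solution of
\begin{equation}\label{el}
h-g=s\Big(\operatorname{div}\big(\nabla K(\nabla h)\big)-\nabla V\cdot\nabla K(\nabla h)\Big).
\end{equation}
This equation is uniformly elliptic, and $g$ and $\nabla V$ are bounded and Lipschitz. Bounded weak solutions of such equations are of class $C^{2,\alpha}$, with interior estimates depending only on these data and on $\sup|h|$ \cite[Chapter 4]{LU}. Applying this on all unit balls shows that $\nabla h$ and $D^2h$ are bounded on $\RR^n$.

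We show that $\Lip h\le L$ by doubling the variables, in the manner of \cite{IL}. Suppose that
$$
M=\sup_{x,y}\big(h(y)-h(x)-L\|y-x\|\big)>0 .
$$
Let $(x,y)$ maximize $h(y)-h(x)-L\|y-x\|-\eps\sqrt{1+x\cdot x}$. As $\eps\to0$ we have $h(y)-h(x)-L\|y-x\|\to M$, so $x\ne y$ for small $\eps$. Let $\xi$ be the gradient of $L\|\cdot\|$ at $y-x$. Then $\|\xi\|_*=L$ and $\nabla K(\xi)=L(y-x)/\|y-x\|$. The first order conditions, and the second order condition for simultaneous translations of $x$ and $y$, give
$$
\nabla h(y)=\xi,\qquad\nabla h(x)=\xi+O(\eps),\qquad D^2h(y)\le D^2h(x)+\eps I .
$$
The divergence in \eqref{el} equals $\operatorname{tr}(D^2K(\nabla h)D^2h)$. Subtracting \eqref{el} at $x$ from \eqref{el} at $y$, we obtain
$$
h(y)-h(x)-\big(g(y)-g(x)\big)\le-sL\,\frac{(\nabla V(y)-\nabla V(x))\cdot(y-x)}{\|y-x\|}+O(\eps).
$$
The left side is at least $M-o(1)$. The right side is at most $O(\eps)$ because $V$ is convex. This is a contradiction.

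\medskip
\emph{Step 3: conclusion.} Since $g_s$ is $L$-Lipschitz, the projection satisfies $\int(f-g)(g_s-g)\,d\mu\le0$. By the Euler--Lagrange equation of $g_s$, tested with $f-g$, this means that
\begin{equation}\label{vi}
\int\nabla K(\nabla g_s)\cdot\nabla(f-g)\,d\mu\ge0 .
\end{equation}
Comparing the energies of $g_s$ and $g$ shows that $g_s\to g$ in $L^2(\mu)$ as $s\to0$, and that $\int K(\nabla g_s)\,d\mu\le\int K(\nabla g)\,d\mu$. Hence $\nabla g_s\to\nabla g$ weakly in $L^2(\mu)$, and then strongly by the uniform convexity of $K$. So \eqref{vi} holds with $g$ in place of $g_s$.

Almost everywhere outside $U$ we have $\nabla(f-g)=0$. Almost everywhere in $U$, Step 1 gives $\nabla K(\nabla g)\cdot\nabla g=L^2$ and $\|\nabla K(\nabla g)\|=L$. This proves \eqref{sun}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{logconcave}]
Choose linear forms $\ell_k$ with $\|x\|=\sup_k|\ell_k(x)|$ for all $x$, and let $P_n=(\ell_1,\dots,\ell_n)$, with values in $(\RR^n,\|\cdot\|_\infty)$. By Proposition \ref{czlog} and Theorem \ref{main}, the images of $\mu$ and $\nu$ under $P_n$ have a $C$-universal coupling, with $C=81\cdot10^5$. By disintegration, it is the image of some $\pi_n\in\Pi(\mu,\nu)$. Since $P_n$ is $1$-Lipschitz,
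$$
\int\Big(\frac{\|P_m(x-y)\|_\infty}{C}-t\Big)_+d\pi_n\le e(t)\qquad\text{for }m\le n\text{ and }t\ge0 .
$$
A weak limit point of $(\pi_n)$ satisfies this inequality for all $m$, and therefore satisfies \eqref{univ}. The last assertion follows from Proposition \ref{maps}, as $C+1\le10^7$.
\end{proof}

\begin{remark}
Let $\mu=e^{-V}d\mathrm{vol}$ be a probability measure on a complete connected Riemannian manifold, with $V$ smooth and $\mathrm{Ric}+\nabla^2V\ge0$. The associated heat semigroup $H_s$ does not increase Lipschitz constants \cite[Section 3.2]{BGL}, so we may take $g_s=H_sg$ in the proof of Proposition \ref{czlog}. Dividing $\int(f-g)(H_sg-g)\,d\mu\le0$ by $s$ and letting $s\to0$ gives $\int\nabla g\cdot\nabla(f-g)\,d\mu\ge0$. Step 1 holds with geodesics in place of segments, and \eqref{sun} follows. Thus these measures also have $10^7$-universal couplings with all targets.
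\end{remark}

\section{Poincar\'e inequalities}

Recall that $\mu$ is doubling if $0<\mu(B(x,2r))\le C_D\,\mu(B(x,r))$ for all balls. It satisfies a $p$-Poincar\'e inequality if there are $C_P$ and $\kappa\ge1$ such that
$$
\frac1{\mu(B)}\int_B|f-f_B|\,d\mu\le C_P\,r\Big(\frac1{\mu(\kappa B)}\int_{\kappa B}|\nabla f|^p\,d\mu\Big)^{1/p}
$$
for all Lipschitz functions $f$ and all balls $B$ of radius $r$. Here $f_B$ is the mean of $f$ on $B$.

\begin{theorem}\label{pi}
If $\mu$ is doubling and satisfies a $1$-Poincar\'e inequality, then it has a $C$-universal coupling with every probability measure, where $C$ depends only on $C_D$, $C_P$ and $\kappa$.
\end{theorem}

\begin{proof}
Here $(CZ)$ is the classical Lipschitz truncation. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. By \cite[Theorem 3.2]{HK}, for $x,y$ outside a null set,
$$
|f(x)-f(y)|\le C_1\,d(x,y)\big(\mathcal M|\nabla f|(x)+\mathcal M|\nabla f|(y)\big).
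$$
So $f$ agrees with a $4C_1\lambda$-Lipschitz function almost everywhere on $\{\mathcal M|\nabla f|\le2\lambda\}$. The complement of this set is contained in $\{\mathcal M((|\nabla f|-\lambda)_+)>\lambda\}$, and $\mathcal M$ is of weak type $(1,1)$. Hence $(CZ)$ holds and Theorem \ref{main} applies.
\end{proof}

This covers densities bounded above and below on compact connected Riemannian manifolds, and on closures of bounded connected Lipschitz domains. The exponent $1$ is sharp.

\begin{proposition}
For every $p>1$ there is a doubling probability measure $\mu$ on the circle that satisfies a $p$-Poincar\'e inequality and has the following property. For every $C$ there is a probability measure $\nu$ such that no $\pi\in\Pi(\mu,\nu)$ satisfies both $\|d\|_{L^1(\pi)}\le CW_1(\mu,\nu)$ and $\|d\|_{L^\infty(\pi)}\le CW_\infty(\mu,\nu)$.
\end{proposition}

\begin{proof}
Let $X=\RR/2\mathbb Z$, represented by $[-1,1)$, and let $\mu=c|x|^\alpha dx$ with $0<\alpha<p-1$. This is an $A_p$ weight, so $\mu$ is doubling and satisfies a $p$-Poincar\'e inequality. Fix $0<\ell<1/4$. For small $m>0$, set
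$$
\nu=\mu+\frac m\ell\big(\mathbf 1_{[\ell,2\ell]}-\mathbf 1_{[-2\ell,-\ell]}\big)\,dx .
$$
Moving the mass $m$ across $0$ gives $W_1\le3\ell m$. On the arc $X\setminus(-\ell,\ell)$, the two distribution functions differ by at most $m$, and the density of $\mu$ is at least $c\ell^\alpha$. Monotone rearrangement along this arc gives $W_\infty\le m/(c\ell^\alpha)$.

Suppose that $\pi$ satisfies both bounds. Let $\zeta:X\to[0,2)$ be the coordinate obtained by cutting the circle at $0$. We have $|\zeta(x)-\zeta(y)|\le d(x,y)$ unless a shortest arc from $x$ to $y$ contains $0$. For $\pi$-almost every pair of the latter kind, $|x|\le CW_\infty$. Therefore
$$
(2-3\ell)\,m=\int\zeta\,d(\mu-\nu)\le3C\ell m+O(m^{1+\alpha}),
$$
where the implicit constant does not depend on $m$. This is false if first $\ell$ and then $m$ are chosen small enough.
\end{proof}

In this example a bottleneck competes with a longer route. A bottleneck that cannot be bypassed does no harm. In the next statement, we extend the definitions of $e$ and of universal couplings to pairs of finite measures of equal mass.

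\begin{proposition}\label{glue}
Let $X=X_1\cup X_2$, where the $X_i$ are closed, $X_1\cap X_2=\{o\}$, and $d(x,y)=d(x,o)+d(o,y)$ for $x\in X_1$ and $y\in X_2$. Let $\mu=\mu_1+\mu_2$, with $\mu_i$ carried by $X_i$. Assume that each $\mu_i$ has a $C$-universal coupling with every measure on $X_i$ of the same mass. Then $\mu$ has an $(8C+2)$-universal coupling with every probability measure $\nu$ on $X$.
\end{proposition}

\begin{proof}
A common atom can be cancelled, in the sense that
\begin{equation}\label{cancel}
e_{\mu',\nu'}(2t)\le e_{\mu'+a\delta_o,\,\nu'+a\delta_o}(t)\qquad(a\ge0).
\end{equation}
Indeed, in a coupling of the enlarged measures, the mass sent from $\mu'$ to the added atom equals the mass sent from the added atom to $\nu'$. Concatenate these moves, and use $(r+r'-2t)_+\le(r-t)_++(r'-t)_+$.

Write $\nu=\nu_1+\nu_2$, with $\nu_i$ carried by $X_i$. By symmetry, assume $m=\nu_1(X)-\mu_1(X)\ge0$. Collapsing either $X_i$ to $o$ is a $1$-Lipschitz map. Together with \eqref{cancel}, this gives
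$$
e_{\mu_1+m\delta_o,\,\nu_1}(2t)\le e(t),\qquad e_{\mu_2,\,\nu_2+m\delta_o}(2t)\le e(t).
$$
Let $\eta\le\nu_1$ be a part of mass $m$ lying as close to $o$ as possible, that is, the restriction of $\nu_1$ to a ball centred at $o$ plus a fraction of its restriction to the boundary sphere. Any coupling of $\mu_1+m\delta_o$ with $\nu_1$ sends the added atom onto a part of $\nu_1$ of mass $m$. Hence
\begin{equation}\label{eta}
\int(d(o,y)-2t)_+\,d\eta(y)\le e(t).
\end{equation}
Gluing with the plan that moves $\eta$ to $o$, and using \eqref{cancel} again, we obtain $e_{\mu_1,\nu_1-\eta}(8t)\le2e(t)$.

Let $\pi'$ be the sum of $C$-universal couplings of $\mu_1$ with $\nu_1-\eta$ and of $\mu_2$ with $\nu_2+m\delta_o$. Then $\int(d/(8C)-t)_+\,d\pi'\le\frac38e(t)$ for all $t$. Glue $\pi'$ with the plan that moves $m\delta_o$ to $\eta$ and leaves the rest in place. The conclusion follows from \eqref{eta} and \eqref{add}.
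\end{proof}

For example, take the uniform measure on the double cone $\{(x',x_n)\in\RR^n:|x'|\le|x_n|\le1\}$, $n\ge2$. Each half is convex, and the Euclidean distance between points of different halves is comparable to the distance through the vertex. So universal couplings exist with all targets on the double cone. On the other hand, $(CZ)$ fails, and with it the $1$-Poincar\'e inequality. Indeed, the inequality of Lemma \ref{coarea} is violated for small $\eps$ by $h=\max(-1,\min(1,x_n/\eps))$, as one sees by taking $\gamma=\mu\otimes\mu$.

\section{Further remarks and consequences}

\begin{remark} (matchings)
Divide $[0,1]^n$ into $N$ congruent cubes of diameter $\delta$, with centres $x_i$, and let $y_1,\dots,y_N\in\RR^n$ be arbitrary. For a permutation $\omega$, put
$$
M_p(\omega)=\Big(\frac1N\sum_i|x_i-y_{\omega(i)}|^p\Big)^{1/p},
$$
with a maximum if $p=\infty$. There is then one permutation $\omega$ such that
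$$
M_p(\omega)\le C\big(\min M_p+\delta\big)\qquad\text{for }p=1,2,3,\dots\text{ and }p=\infty,
$$
where $C$ is an absolute constant.

To see this, apply Theorem \ref{logconcave} to the uniform measure and $\frac1N\sum_j\delta_{y_j}$, and collapse each cube to its centre. This gives a doubly stochastic matrix, hence by Birkhoff's theorem a random permutation, with $\mathbb E M_p^p\le m_p^p$, where $m_p=10^7(\min M_p+\delta)+\delta$. The probability that $M_p>3m_p$ for some integer $p$ is at most $\sum_{p\ge1}3^{-p}<1$. The case $p=\infty$ follows by letting $p\to\infty$.

In particular, the compatibility of the bounds of \cite{AKT} and \cite{LS} has nothing to do with randomness. We do not address the finer, coordinatewise bounds in Talagrand's conjecture.
\end{remark}

\begin{remark} (strong approximation)
Theorem \ref{logconcave} applies to Wiener measure on $C[0,1]$. Thus any continuous process $Y$ can be coupled with a Brownian motion $B$ so that all the $L^p$ norms of $\sup_t|Y_t-B_t|$ are within an absolute factor of their smallest possible values. For instance, bounds $W_p\le ap$ obtained from a different construction for each $p$ automatically yield one coupling with exponential tails at scale $a$. Likewise, Corollary \ref{holder} holds with an absolute constant whenever one of the two measures is log-concave.
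\end{remark}

\begin{remark} (the constant)
We have made no effort to optimize the constant, but it cannot be $1$ in the Euclidean plane. Let $\mu$ be the standard Gaussian measure and $\nu=\frac13\delta_a+\frac23\delta_{-a}$, with $a\ne0$. For $p=2$ and $p=4$, the unique optimal plan sends the set $\{|x+a|^p-|x-a|^p>c_p\}$ to $a$, for some $c_p>0$. This set is a half-plane for $p=2$. For $p=4$ it is $\{8(a\cdot x)(|x|^2+|a|^2)>c_4\}$, which is not.
\end{remark}

\begin{remark} (concave costs)
The range of exponents in \eqref{allp} cannot be extended below $1$, even on the line. Let $\mu$ and $\nu$ be uniform on $[0,1]$ and $[\eps,1+\eps]$, and let $0<p<1$. Moving $[0,\eps]$ to $[1,1+\eps]$ gives $\int d^p\,d\pi=\eps$. On the other hand, $W_1=W_\infty=\eps$. So a coupling with $d\le CW_\infty$ has $\int d^p\,d\pi\ge(C\eps)^{p-1}\eps$, which is much larger as $\eps\to0$.
\end{remark}

\end{document}
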